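\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}

\newcommand{\bC}{{\mathbb C}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\bR}{{\mathbb R}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\Gr}{{\rm Gr}}
\newcommand{\Ann}{{\rm Ann}}
\newcommand{\IC}{{\rm IC}}
\newcommand{\IH}{{\rm IH}}
\newcommand{\Res}{{\rm Res}}
\newcommand{\db}{\overline{\partial}}
\newcommand{\ra}{\rightarrow}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\title[Twisted cohomology of matroids]{Hodge theory for the twisted cohomology of matroids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the Aomoto cohomology of an arbitrary matroid, with real
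or Hermitian matrix weights, carries a mixed Hodge structure. The
corresponding intersection cohomology has a Hodge decomposition and
satisfies hard Lefschetz and the Hodge--Riemann relations. For a
complex hyperplane arrangement and a rank one unitary local system
with residues in $[-1,1)$, our filtration is the usual Hodge
filtration. In this range the matroid therefore determines the Hodge
filtration itself, and not only the alternating sums recorded by the
spectrum.
\end{abstract}

\maketitle

\section{Introduction}

We prove two theorems on the Aomoto complex, the combinatorial model
for the cohomology of a local system on the complement of a hyperplane
arrangement. The first, Theorem \ref{thmPure}, holds for every
matroid, realizable or not. The weights may be arbitrary real numbers
with sum zero or, more generally, Hermitian matrices satisfying the
integrability relations. We attach to these data a twisted
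intersection cohomology, and prove that it has a Hodge decomposition
and satisfies Poincar\'e duality, hard Lefschetz, and the
Hodge--Riemann relations. For zero weights this is the theorem of
Adiprasito--Huh--Katz \cite{AHK}, on which the proof relies. For other
weights, classes of type $(p,q)$ with $p\ne q$ appear. It follows that
Aomoto cohomology always has a mixed Hodge structure (Theorem
\ref{thmMixed}). For non-resonant weights this structure is pure, and
it is polarized by the classical twisted intersection form (Corollary
\ref{corGeneric}).

\medskip

The second, Theorem \ref{thmComparison}, concerns complex
arrangements. Budur \cite{Bu} and Budur--Saito \cite{BS} showed that
the Hodge spectrum is combinatorial. The multiplicities in the
spectrum are alternating sums, over $k$, of the numbers
$\dim\Gr_F^pH^k(U,\cV)$, where $\cV$ is a rank one unitary local
system on the projective complement $U$. On the other hand, if no
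residue is a positive integer, then $H^k(U,\cV)$ is Aomoto cohomology
by \cite{ESV}, \cite{STV}. We show that when the residues lie in
$[-1,1)$, this isomorphism carries our combinatorial filtration to the
Hodge filtration. Thus each subspace $F^pH^k(U,\cV)$, written in
logarithmic forms, is the same for all realizations of the matroid.
Resonant weights are allowed. Corollary \ref{corMilnor} applies this to
Milnor fibers.

\medskip

Not every unitary local system has residues in this range. In
particular, we do not decide whether the first Betti number of the
Milnor fiber is combinatorial; see \cite{XYZ} for recent progress on
that problem. Some restriction is unavoidable in a theory valid for
all matroids: Example (d) exhibits a non-resonant character for which
the spectrum formula, applied to the Fano matroid, gives a negative
number.

\medskip

The closest earlier work is the following. The top step of the Hodge
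filtration is described by square integrable logarithmic forms, see
Looijenga \cite{Lo}. The twisted intersection form was computed by
Matsumoto \cite{Ma} for generic arrangements. Lam \cite{La} studies it
for matroids and relates it to the contravariant form of
Schechtman--Varchenko \cite{SV}. Our complex is a twist of the Gysin
model of Bibby--Denham--Feichtner \cite{BDF} and Amini--Piquerez
\cite{AP}, and its intersection subcomplex is patterned on \cite{CKS},
\cite{KK}. The use of a finite dimensional Laplacian to pass a
polarization to cohomology comes from \cite{Sa}, \cite{GN}.
Adiprasito--Bj\"orner (\cite{AB}, Section 9) use Chow groups of stars,
together with the signs of a linear form on the rays, to prove a
vanishing theorem for half of a Bergman fan. Harmonic cochains on fans
also serve to prove a vanishing theorem in \cite{Pg}. We claim no
novelty for vanishing statements, which for Aomoto cohomology go back
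to Yuzvinsky \cite{Yu}. What is added here is the Hodge decomposition,
its polarization, and its agreement with geometry.

\medskip

Section 2 collects the facts we use about Chow rings, Orlik--Solomon
algebras, and wonderful models. In section 3 we establish K\"ahler
identities for a weighted matroid and prove Theorem \ref{thmPure}.
Section 4 treats Aomoto cohomology. Section 5 contains the comparison
with local systems and the application to the spectrum. Section 6 is
devoted to examples.

\section{Notation and Review}

\noindent{\bf Notation.} Let $M$ be a simple matroid of rank
$n+1\ge2$ on a finite set $S$. Let $\cG$ be the set of nonempty proper
connected flats. A subset $\sigma\subset\cG$ is {\it nested} if no join
of two or more pairwise incomparable members of $\sigma$ lies in
$\cG\cup\{S\}$. Two incomparable members of a nested set are the
connected components of their join. The nested sets index the cones of
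a unimodular fan $\Sigma$ of dimension $n$, supported on the Bergman
fan of $M$. See \cite{DP}, \cite{FY}.

For a family $(m_e)_{e\in S}$ of numbers or operators and a subset
$Z\subset S$, write $m_Z=\sum_{e\in Z}m_e$. Put
$$R=\{m\in\bC^S\ |\ m_S=0\},\qquad
R_\sigma=\{m\in R\ |\ m_Z=0\text{ for all }Z\in\sigma\}.$$
If $\sigma$ is nested, the map $R\ra\bC^\sigma$, $m\mapsto(m_Z)$, is
onto.

\medskip
\noindent{\bf Chow rings.} Let $A$ be the quotient of
$\bC[x_Z]_{Z\in\cG}$ by the monomials $x_\sigma=\prod_{Z\in\sigma}x_Z$
with $\sigma$ not nested, and by the linear forms
\begin{equation}\label{linear}
\sum_{Z\in\cG}m_Zx_Z,\qquad m\in R.
\end{equation}
The ring $A$ is graded and defined over $\bR$. There is an isomorphism
$\deg:A^n\ra\bC$ with $\deg x_\sigma=1$ for every maximal nested set
$\sigma$. We extend it by zero to the other degrees. Put
$A_\sigma=A/\Ann(x_\sigma)$, which is zero unless $\sigma$ is nested.
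Fix an {\it ample} class $\ell\in A^1$, that is, the class of a strictly
convex piecewise linear function on $\Sigma$. Such classes exist.

\begin{thm}\label{thmAHK}(\cite{AHK}; \cite{ADH}, Theorem 1.6.)
Let $\sigma$ be nested. Then $A_\sigma$ is the Chow ring of the star of
$\sigma$ in $\Sigma$, and it vanishes in degrees $>n-|\sigma|$. If
$r=n-|\sigma|-2j\ge0$, then $\ell^r:A_\sigma^j\ra A_\sigma^{j+r}$ is
bijective, and
$$(-1)^j\deg(a\,\overline{a}\,\ell^rx_\sigma)>0$$
for every nonzero $a\in A^j_\sigma$ with $\ell^{r+1}a=0$.
\end{thm}

\noindent{\bf Orlik--Solomon algebras.} Let $B$ be the projective
Orlik--Solomon algebra of $M$ over $\bC$. It is the subalgebra of the
usual one generated by the elements $\omega_m=\sum_e m_e\omega_e$ with
$m\in R$.

Take exterior variables $\tau_Z$ for $Z\in\cG$, and write $\tau_\rho$ for
their product over $\rho\subset\cG$ in a fixed order. For $a\in A^j$,
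give $a\tau_\rho$ the degree $2j+|\rho|$. On $A\otimes\bigwedge(\tau_Z)$
consider the odd derivations
$$g_Z=x_Z\,\frac{\partial}{\partial\tau_Z},\qquad g=\sum_Zg_Z .$$
For $\sigma$ nested, the {\it Gysin complex} of the star of $\sigma$ is
the differential graded algebra
$$K_\sigma=\bigoplus_{\rho\cap\sigma=\emptyset}A_{\sigma\cup\rho}\,\tau_\rho,$$
with differential induced by $g$. By (\ref{linear}), the element
$\sum m_Z\tau_Z$ is a cocycle of $K_\sigma$ for each $m\in R_\sigma$. Let
$B_\sigma$ be the $\bC$-subalgebra generated by these cocycles.

\begin{thm}\label{thmGysin}(\cite{BDF}, \cite{AP}, \cite{Zh}.)
The inclusion $(B_\sigma,0)\ra(K_\sigma,g)$ is a quasi-isomorphism. The
assignment $\omega_m\mapsto\sum m_Z\tau_Z$ identifies $B$ with
$B_\emptyset$.
\end{thm}

\noindent{\bf Arrangements.} Suppose that $M$ is realized by linear
forms $f_e$ on $\bC^{n+1}$. Let $U\subset\bP^n$ be the complement of the
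hyperplanes, and let $Y$ be the wonderful model of \cite{DP} attached
to $\cG$. Its boundary $E=\bigcup_{Z\in\cG}E_Z$ has simple normal
crossings. The intersection $Y_\sigma=\bigcap_{Z\in\sigma}E_Z$ is
nonempty exactly when $\sigma$ is nested, and it is then connected. Let
$E^\sigma$ be the divisor cut on $Y_\sigma$ by the remaining components.
Then $Y_\sigma-E^\sigma$ is a product of arrangement complements. We view
$\omega_m$ as the logarithmic form $\sum m_e\,df_e/f_e$. Its residue
along $E_Z$ is $m_Z$.

\begin{thm}\label{thmForms}(See \cite{ESV}, \cite{DP}.)
One has $H^q(Y_\sigma,\Omega^p_{Y_\sigma}(\log E^\sigma))=0$ for $q>0$.
The algebra of global logarithmic forms on $Y_\sigma$ is generated by the
restrictions of the $\omega_m$ with $m\in R_\sigma$. Such a $p$-form is
zero if all its $p$-fold residues are zero.
\end{thm}

The $p$-fold residues of an element of $\bigwedge^pR_\sigma$ are the
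coefficients of its image in $K_\sigma$. So the algebra of global
logarithmic forms on $Y_\sigma$ is $B_\sigma$, as a quotient of
$\bigwedge R_\sigma$.

\section{K\"ahler identities for weighted matroids}

We begin with linear algebra. Let $C=\bigoplus C^{p,q}$ be a finite
dimensional bigraded complex vector space, and put
$C^k=\bigoplus_{p+q=k}C^{p,q}$. Let $Q$ be a Hermitian form on $C$, and
let $L$ be a $Q$-self-adjoint operator of type $(1,1)$. We say that
$(C,Q,L)$ is {\it polarized of dimension $N$} if:

\smallskip
(P1) $Q(C^{p,q},C^{p',q'})=0$ unless $(p',q')=(N-q,N-p)$;

(P2) $L^r:C^{N-r}\ra C^{N+r}$ is bijective for all $r\ge0$;

(P3) $(-1)^qQ(x,L^rx)>0$ whenever $0\ne x\in C^{p,q}$, $r=N-p-q\ge0$,
and $L^{r+1}x=0$.

\smallskip\noindent
These are hard Lefschetz and the Hodge--Riemann relations. By the
Lefschetz decomposition they imply that $Q$ is nondegenerate, which is
Poincar\'e duality.

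\begin{lem}\label{lemKahler}
Let $(C,Q,L)$ be polarized of dimension $N$. Let $\partial$ be an
operator of type $(1,0)$ commuting with $L$, and let $\db$ be its
$Q$-adjoint. Assume that $D=\partial+\db$ has square zero. Let
$H^{p,q}\subset H(C,D)$ be the space of classes of $D$-closed elements of
$C^{p,q}$. Then:

(a) $H(C,D)=\bigoplus H^{p,q}$, and this space is polarized of dimension
$N$ by $Q$ and $L$;

(b) $D$ is strict for the filtration $\bigoplus_{p'\ge p}C^{p',\bullet}$,
which induces $\bigoplus_{p'\ge p}H^{p',\bullet}$ on cohomology, and
likewise for the second index.
\end{lem}

\begin{proof}
By (P1), $\db$ has type $(0,1)$, and it commutes with $L$. Separating
types in $D^2=0$ gives
\begin{equation}\label{squares}
\partial^2=\db^2=\{\partial,\db\}=0,
\end{equation}
where $\{\ ,\ \}$ is the anticommutator.

Let $h$ act on $C^k$ by $k-N$. By (P2) there is a unique operator
$\Lambda$ of type $(-1,-1)$ with $[L,\Lambda]=h$, and $C$ becomes an
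$\mathfrak{sl}_2$-module. Put $w=e^Le^{-\Lambda}e^L$. For a primitive
element $x\in C^{N-r}$,
\begin{equation}\label{weyl}
w\left(\frac{L^jx}{j!}\right)=(-1)^j\frac{L^{r-j}x}{(r-j)!}.
\end{equation}
Let $\epsilon$ act on $C^{p,q}$ by $(-1)^q$, and define
$(x,y)=Q(\epsilon x,wy)$. The summands of the bigraded Lefschetz
decomposition are mutually orthogonal for this pairing. By (\ref{weyl})
and (P3), it is a positive definite Hermitian form on each of them.
Hence it is an inner product. If $X$ has type $(a,b)$ and $Q$-adjoint
$X^\dagger$, then its adjoint for the inner product is
$$X^*=(-1)^b\,w^{-1}X^\dagger w.$$

Let $X$ be $\partial$ or $\db$. Then $[L,X]=0$ and $[h,X]=X$. If
$X\ne0$, the operators $[\Lambda,X]$ and $X=[L,[\Lambda,X]]$ therefore
span a two dimensional irreducible submodule of ${\rm End}(C)$. Formula
(\ref{weyl}) for this submodule gives $w^{-1}Xw=[\Lambda,X]$. We obtain
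the K\"ahler identities
\begin{equation}\label{kahler}
\partial^*=[\Lambda,\db],\qquad \db^*=-[\Lambda,\partial].
\end{equation}
Now take the commutator of $\Lambda$ with each equation in
(\ref{squares}). By (\ref{kahler}) this yields
$$\{\partial,\db^*\}=\{\db,\partial^*\}=0,\qquad
\{\partial,\partial^*\}=\{\db,\db^*\}.$$
Thus $\Delta=\{D,D^*\}$ equals $2\{\partial,\partial^*\}=2\{\db,\db^*\}$,
and it preserves types. Since $[L,\partial^*]=\db$, we also have
$[L,\Delta]=2\{\partial,\db\}=0$. An operator commuting with $L$ and $h$
commutes with $\Lambda$. So $\ker\Delta$ is a bigraded
$\mathfrak{sl}_2$-submodule, and it inherits (P1)--(P3).

The form $Q$ descends to $H(C,D)$ because $D$ is $Q$-self-adjoint. The
map $\ker\Delta\ra H(C,D)$ is bijective, and the orthogonal projection
to $\ker\Delta$ preserves types. This proves (a) and the description of
the induced filtrations. Finally, $\ker\Delta$ also computes the
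cohomology of $\db$ and of $\partial$. The spectral sequences of the two
filtrations therefore degenerate at $E_1$, which is the strictness in
(b).
\end{proof}

\noindent{\bf Weights.} Let $V$ be a finite dimensional complex vector
space with an inner product $\langle\ ,\ \rangle$. A {\it system of
weights} on $M$ is a family $\lambda=(\lambda_e)_{e\in S}$ of
self-adjoint operators on $V$ such that
$$\lambda_S=0,\qquad [\lambda_e,\lambda_Z]=0\ \text{ for every flat $Z$
of rank two and every }e\in Z.$$
For an arrangement, these relations say that
$d+\sum\lambda_e\,df_e/f_e$ is a flat connection on $U$. For $V=\bC$, a
system of weights is any real vector with sum zero.

\begin{lem}\label{lemCommute}
If $\sigma$ is nested, the operators $\lambda_Z$ with $Z\in\sigma$
commute.
\end{lem}

\begin{proof}
Let $Z$ be a flat and $e\in Z$. The rank two flats between $e$ and $Z$
partition $Z-\{e\}$, so $[\lambda_e,\lambda_Z]=0$. This settles the case
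of comparable flats. If $Z,Z'\in\sigma$ are incomparable, then
$\{e,e'\}$ is a flat for all $e\in Z$ and $e'\in Z'$. Hence
$[\lambda_e,\lambda_{e'}]=0$.
\end{proof}

\noindent{\bf The twisted complex.} Define
$$K=K_\emptyset\otimes V=\bigoplus_\sigma(A_\sigma\otimes V)\,\tau_\sigma,
\qquad D=\sum_{Z\in\cG}(g_Z+\lambda_Z\tau_Z),$$
where $\tau_Z$ acts by left multiplication. The anticommutator
$\{g_Z,\tau_{Z'}\}$ is $x_Z$ if $Z=Z'$, and is zero otherwise. Hence
$$D^2=\sum_Z\lambda_Zx_Z+
\frac12\sum_{Z,Z'}[\lambda_Z,\lambda_{Z'}]\,\tau_Z\tau_{Z'}.$$
The first sum vanishes by (\ref{linear}), applied to each matrix entry
of $\lambda$. The second vanishes by Lemma \ref{lemCommute}, since
$\tau_Z\tau_{Z'}=0$ on $K$ unless $\{Z,Z'\}$ is nested. So $D^2=0$.

Let $P_Z^+$, $P_Z^-$, $P_Z^0$ be the spectral projections of $\lambda_Z$
for the positive, negative, and zero eigenvalues. For $\sigma$ nested
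and $s:\sigma\ra\{+,-,0\}$, let $V_s$ be the image of
$\prod_{Z\in\sigma}P_Z^{s(Z)}$. For fixed $\sigma$, the $V_s$ form an
orthogonal decomposition of $V$. Thus
\begin{equation}\label{pieces}
K=\bigoplus_{\sigma,s,j}(A^j_\sigma\otimes V_s)\,\tau_\sigma .
\end{equation}
Let $s_+,s_-,s_0$ denote the numbers of elements of $\sigma$ on which
$s$ takes each value.

Let $W_iK$ be the sum of the terms with $s_0\le i$. This is a
subcomplex, because $g_Z$ removes $Z$ from $\sigma$, while
$\lambda_Z\tau_Z$ adds $Z$ with a nonzero sign. For the same reason
\begin{equation}\label{grW}
\Gr^W_iK=\bigoplus_{|\rho|=i}\IC_\rho,
\end{equation}
where $\IC_\rho$ is the sum of the terms with $s^{-1}(0)=\rho$, with
differential $\sum_{Z\notin\rho}(g_Z+\lambda_Z\tau_Z)$. We bigrade
$\IC_\rho$ by giving the term $(\sigma,s,j)$ the type
$$(j+s_+,\ j+s_-).$$
We define a Hermitian form $Q$ on $\IC_\rho$ by declaring terms with
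different $(\sigma,s)$ orthogonal, and setting
\begin{equation}\label{defQ}
Q\big((a\otimes v)\tau_\sigma,(b\otimes v')\tau_\sigma\big)=
\deg(a\,\overline{b}\,x_\sigma)\cdot
\Big\langle\prod_{Z\in\sigma-\rho}\lambda_Z^{-1}v,\ v'\Big\rangle .
\end{equation}
The inverses are taken on $V_s$. The {\it twisted intersection
cohomology} of $M$ is
$$\IH^k(M,\lambda)=H^k(\IC_\emptyset).$$

\begin{thm}\label{thmPure}
Let $M$ be any simple matroid of rank $n+1$, and let $\lambda$ be a
system of weights. Let $\IH^{p,q}$ be the space of classes of cocycles
of type $(p,q)$. Then, for every ample class $\ell$:

(a) $\IH^k(M,\lambda)=\bigoplus_{p+q=k}\IH^{p,q}$;

(b) $Q$ induces a perfect pairing between $\IH^{p,q}$ and
$\IH^{n-q,n-p}$;

(c) $\ell^{n-k}:\IH^k(M,\lambda)\ra\IH^{2n-k}(M,\lambda)$ is bijective
for $k\le n$;

(d) $(-1)^qQ(x,\ell^{n-k}x)>0$ for every nonzero $x\in\IH^{p,q}$ with
$k=p+q\le n$ and $\ell^{n-k+1}x=0$.

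More generally, for every nested set $\rho$, the conclusions of Lemma
\ref{lemKahler} hold for $(\IC_\rho,Q,\ell)$ with $N=n-|\rho|$.
\end{thm}

\begin{proof}
We check the hypotheses of Lemma \ref{lemKahler} for $\IC_\rho$.
Multiplication by $\ell$ has type $(1,1)$ and is $Q$-self-adjoint. The
form $Q$ pairs the term $(\sigma,s,j)$, of type $(p,q)$, only with the
term $(\sigma,s,n-|\sigma|-j)$. Since $|\sigma|=|\rho|+s_++s_-$, the
latter has type $(N-q,N-p)$. This is (P1). Moreover
$$N-p-q=n-|\sigma|-2j,$$
so (P2) follows from Theorem \ref{thmAHK}. The operator
$\prod_{Z\in\sigma-\rho}\lambda_Z^{-1}$ is definite on $V_s$, of sign
$(-1)^{s_-}$. By Theorem \ref{thmAHK} again, the form
$Q(x,\ell^{N-p-q}x)$ is definite on the primitive part of the term
$(\sigma,s,j)$, of sign $(-1)^{j+s_-}=(-1)^q$. This is (P3).

The differential of $\IC_\rho$ is the sum of
$$\partial=\sum_{Z\notin\rho}\big(\lambda_ZP_Z^+\tau_Z+P_Z^-g_Z\big),
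\qquad
\db=\sum_{Z\notin\rho}\big(\lambda_ZP_Z^-\tau_Z+P_Z^+g_Z\big).$$
The operator $\lambda_ZP_Z^+\tau_Z$ raises $s_+$ by one. The operator
$P_Z^-g_Z$ raises $j$ by one and lowers $s_-$ by one. So $\partial$ has
type $(1,0)$, and it commutes with $\ell$.

It remains to see that $\db$ is the $Q$-adjoint of $\partial$. Let
$Z\notin\sigma$ with $\sigma\cup\{Z\}$ nested. Take
$x=(a\otimes v)\tau_\sigma$ and $y=(b\otimes v')\tau_Z\tau_\sigma$ in
$\IC_\rho$. By Lemma \ref{lemCommute} and (\ref{defQ}),
\begin{align*}
Q(\lambda_ZP_Z^\pm\tau_Zx,\ y)
&=\deg(a\,\overline b\,x_Zx_\sigma)\cdot
\Big\langle\prod_{Z'\in\sigma-\rho}\lambda_{Z'}^{-1}P_Z^\pm v,\ v'\Big\rangle\\
&=Q(x,\ P_Z^\pm g_Zy).
\end{align*}
For all other pairs of terms both sides vanish. Thus
$\lambda_ZP_Z^\pm\tau_Z$ and $P_Z^\pm g_Z$ are $Q$-adjoint, and hence so
are $\partial$ and $\db$. Lemma \ref{lemKahler} now applies, and
(a)--(d) are the case $\rho=\emptyset$.
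\end{proof}

\begin{rem}
The subspaces $\IH^{p,q}$ do not depend on $\ell$. No symmetry between
$\IH^{p,q}$ and $\IH^{q,p}$ is asserted. As for a unitary local system,
exchanging $p$ and $q$ corresponds to replacing $\lambda$ by $-\lambda$.
\end{rem}

\section{Hodge structure on Aomoto cohomology}

Put $\omega_\lambda=\sum_e\omega_e\otimes\lambda_e\in
B^1\otimes{\rm End}(V)$. Under Theorem \ref{thmGysin} this element
becomes $\sum\lambda_Z\tau_Z$. So $B\otimes V$ is a subcomplex of $K$, on
which $D$ is multiplication by $\omega_\lambda$. This subcomplex is the
{\it Aomoto complex}. We denote its cohomology by $H^k(M,\lambda)$.

\begin{lem}\label{lemAomoto}
The inclusion $(B\otimes V,\omega_\lambda)\ra(K,D)$ is a
quasi-isomorphism.
\end{lem}

\begin{proof}
Filter both complexes by $j+|\sigma|$. This number is preserved by $g$
and raised by one by $\sum\lambda_Z\tau_Z$. The associated graded map is
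a quasi-isomorphism by Theorem \ref{thmGysin}.
\end{proof}

In terms of (\ref{pieces}), define two decreasing filtrations on $K$:
$$F^pK=\bigoplus_{j+s_++s_0\ge p}(A^j_\sigma\otimes V_s)\tau_\sigma,
\qquad
\overline F^qK=\bigoplus_{j+s_-+s_0\ge q}(A^j_\sigma\otimes V_s)\tau_\sigma .$$
They consist of subcomplexes. Indeed, each of $\lambda_ZP_Z^\pm\tau_Z$
and $P_Z^\pm g_Z$ raises one of the two indices and preserves the other,
while $P_Z^0g_Z$ preserves both. Let $F^p$, $\overline F^q$, and
$W_{k+i}$ be the images in $H^k(M,\lambda)$ of $H^k(F^pK)$,
$H^k(\overline F^qK)$, and $H^k(W_iK)$.

\begin{thm}\label{thmMixed}
The filtrations $W,F,\overline F$ form a complex mixed Hodge structure
on $H^k(M,\lambda)$. That is, for every $m$,
$$\Gr^W_mH^k(M,\lambda)=\bigoplus_{p+q=m}F^p\cap\overline F^q,$$
where on the right we use the induced filtrations. The spectral
sequence of $(K,F)$ degenerates at $E_1$, and that of $(K,W)$ at $E_2$.
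\end{thm}

\begin{proof}
On a summand $\IC_\rho$ of (\ref{grW}), the filtrations $F$ and
$\overline F$ are those of the bigrading, each shifted by $i=|\rho|$. An
element of degree $k$ in $K$ has total degree $k-i$ in that bigrading.
By Theorem \ref{thmPure}, the differential of $\Gr_i^WK$ is therefore
strict for $F$ and $\overline F$, and these define a pure complex Hodge
structure of weight $k+i$ on $H^k(\Gr_i^WK)$.

Consider the direct sum of $K$ and its complex conjugate, with the real
structure exchanging the summands. Filter the first summand by $F$ and
the second by the conjugate of $\overline F$. By the previous paragraph
this is a real mixed Hodge complex. The cohomology of a mixed Hodge
complex is a mixed Hodge structure, and its Hodge and weight spectral
sequences degenerate at $E_1$ and $E_2$ respectively (\cite{De2},
8.1.9). Restricting to the summand $K$ gives the claim.
\end{proof}

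Call $\lambda$ {\it non-resonant} if $\lambda_Z$ is invertible for all
$Z\in\cG$. For $\eta\in B^n\otimes V$ and a maximal nested set $\sigma$,
let $\Res_\sigma\eta\in V$ be the coefficient of $\tau_\sigma$ in $\eta$.
For an arrangement this is the iterated residue at the point $Y_\sigma$.

\begin{cor}\label{corGeneric}
Let $\lambda$ be non-resonant. Then $H^k(M,\lambda)=0$ for $k\ne n$, and
$$H^n(M,\lambda)=\bigoplus_{p+q=n}H^{p,q},\qquad
H^{p,q}=F^p\cap\overline F^q.$$
The twisted intersection form
$$Q(\eta,\eta')=\sum_{\sigma\ {\rm maximal}}
\Big\langle\prod_{Z\in\sigma}\lambda_Z^{-1}\,\Res_\sigma\eta,\
\Res_\sigma\eta'\Big\rangle$$
is well defined on $H^n(M,\lambda)$. The decomposition is orthogonal for
$Q$, and $(-1)^qQ$ is positive definite on $H^{p,q}$. In particular, the
signature of $Q$ is $\sum(-1)^q\dim H^{p,q}$.
\end{cor}

\begin{proof}
Here $K=\IC_\emptyset$, so $H^k(M,\lambda)=\IH^k(M,\lambda)$. This space
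vanishes for $k>n$ because $B^k=0$, and for $k<n$ by duality. Hence
every class of degree $n$ is primitive. The displayed form is the
restriction of (\ref{defQ}) to $B^n\otimes V$. Now apply Theorem
\ref{thmPure}.
\end{proof}

\section{Hodge filtration and spectrum of hyperplane arrangements}

From now on $V=\bC$. Put $\cG_-=\{Z\in\cG\ |\ \lambda_Z<0\}$. We first
give a description of $F$ which involves only quotients of the
Orlik--Solomon algebra. This part holds for every matroid.

\medskip
\noindent{\bf A second model for the filtration.} For $\sigma$ nested,
let
$$K(\sigma)=\bigoplus_{\rho\subset\cG}A_{\sigma\cup\rho}\,\tau_\rho .$$
In contrast with $K_\sigma$, here $\rho$ may meet $\sigma$. This is a
quotient of the differential graded algebra $(K,g)$. Let
$B(\sigma)\subset K(\sigma)$ be the image of $B$. For each $Z\in\sigma$
choose $m^Z\in R$ with $m^Z_Z=1$ and $m^Z_{Z'}=0$ for the other
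$Z'\in\sigma$.

\begin{lem}\label{lemLocal}
The inclusion $(B(\sigma),0)\ra(K(\sigma),g)$ is a quasi-isomorphism,
and $B(\sigma)=B_\sigma\otimes\bigwedge(\omega_{m^Z}\,|\,Z\in\sigma)$.
\end{lem}

\begin{proof}
As an algebra, $K(\sigma)=K_\sigma\otimes\bigwedge(\tau_Z\,|\,Z\in\sigma)$.
The cocycle $\omega_{m^Z}$ differs from $\tau_Z$ by an element of
$K_\sigma$ of degree one, so we may use it as a generator in place of
$\tau_Z$. The space $R$ is spanned by $R_\sigma$ and the $m^Z$. Both
claims now follow from Theorem \ref{thmGysin}.
\end{proof}

Introduce further exterior variables $u_Z$ for $Z\in\cG_-$, of degree one
and anticommuting with the $\tau$'s. Summing over nested sets, define
$$T=\bigoplus_{\sigma\subset\cG_-}u_\sigma B(\sigma)\ \subset\
T'=\bigoplus_{\sigma\subset\cG_-}u_\sigma K(\sigma).$$
The differential is $D+\sum u_Z$, where multiplication by $u_Z$ uses the
quotient map $K(\sigma)\ra K(\sigma\cup\{Z\})$. Let $G^pT'$ be the sum of
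the terms $A^j_{\sigma\cup\rho}u_\sigma\tau_\rho$ with $j+|\rho|\ge p$. On
$T$ this is the filtration by the degree in $B(\sigma)$. Setting all
$u_Z$ equal to zero gives a map of complexes $\pi:T'\ra K$, which sends
$T$ to $B$.

\begin{prop}\label{propModel}
The complexes $\Gr_F^pK$ and $\Gr_G^pT$ are quasi-isomorphic, and
$F^pH^k(M,\lambda)$ is the image of
$\pi:H^k(G^pT)\ra H^k(B,\omega_\lambda)$.
\end{prop}

\begin{proof}
The differential of $\Gr_GT'$ is $g+\sum u_Z$. Filtering by $|\sigma|$ and
using Lemma \ref{lemLocal}, we see that $(T,G)\ra(T',G)$ is a filtered
quasi-isomorphism. So it suffices to find a filtered quasi-isomorphism
$\phi:(K,F)\ra(T',G)$ with $\pi\phi={\rm id}$.

Let $\phi$ be the map of $A$-algebras given by
$$\phi(\tau_Z)=\tau_Z+\lambda_Z^{-1}u_Z\ \text{ if }Z\in\cG_-,\qquad
\phi(\tau_Z)=\tau_Z\ \text{ otherwise}.$$
It sends $A^j_\rho\tau_\rho$ into the sum of the terms
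$A^j_\rho u_\sigma\tau_{\rho-\sigma}$ with $\sigma\subset\rho\cap\cG_-$.
Hence it is well defined. Since $A^j_\rho\tau_\rho$ has $F$-index
$j+|\rho-\cG_-|$, it also follows that $\phi(F^p)\subset G^p$. The map
$\phi$ commutes with $g$, and it sends $\sum\lambda_Z\tau_Z$ to
$\sum\lambda_Z\tau_Z+\sum u_Z$. So it is a map of complexes, and clearly
$\pi\phi={\rm id}$.

The graded map $\Gr\,\phi$ replaces $\tau_Z$ by $\lambda_Z^{-1}u_Z$ for
every $Z\in\cG_-$. It is therefore an isomorphism onto the subcomplex of
$\Gr_GT'$ formed by the terms $A_{\sigma\cup\rho}u_\sigma\tau_\rho$ with
$\rho\cap\cG_-=\emptyset$. We claim that the quotient by this subcomplex
is acyclic. Filter it by $|\rho|$, which $g$ lowers. The associated
graded complex is a direct sum, over the sets $\rho$ meeting $\cG_-$, of
the complexes $\bigoplus_\sigma A_{\sigma\cup\rho}u_\sigma\tau_\rho$ with
differential $\sum u_Z$. Choose $Z\in\rho\cap\cG_-$. The ring
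$A_{\sigma\cup\rho}$ does not change when $Z$ is removed from $\sigma$. So
$\partial/\partial u_Z$ is well defined on this summand, and it is a
contracting homotopy.
\end{proof}

\begin{cor}\label{corFormula}
Let $b_\sigma(t)=\sum_p\dim B^p_\sigma\cdot t^p$. Then
$$\sum_{p,k}(-1)^{k-p}\dim\Gr_F^pH^k(M,\lambda)\cdot t^p=
\sum_{\sigma\subset\cG_-\ {\rm nested}}(-1-t)^{|\sigma|}\,b_\sigma(t).$$
\end{cor}

\begin{proof}
By Theorem \ref{thmMixed} and Proposition \ref{propModel},
$\Gr_F^pH^k(M,\lambda)\cong H^k(\Gr_G^pT)$. Take Euler characteristics and
use Lemma \ref{lemLocal}.
\end{proof}

\noindent{\bf Local systems.} Assume now that $M$ is realized by a
complex arrangement. Let $\cV_\lambda$ be the local system of horizontal
sections of $\nabla=d+\omega_\lambda$ on $\cO_U$. It is unitary, with
monodromy $\exp(-2\pi i\lambda_e)$ around $\{f_e=0\}$. Let
$\overline\cV_\lambda$ be the Deligne extension to $Y$ with residues in
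$[0,1)$. The Hodge filtration on $H^k(U,\cV_\lambda)$ is induced by the
subcomplexes $\Omega_Y^{\ge p}(\log E)\otimes\overline\cV_\lambda$ of the
logarithmic de Rham complex, see \cite{Ti}.

\begin{thm}\label{thmComparison}
Suppose that $-1\le\lambda_Z<1$ for all $Z\in\cG$. Then the natural
isomorphism
$$H^k(M,\lambda)\xrightarrow{\ \sim\ }H^k(U,\cV_\lambda)$$
of \cite{ESV}, \cite{STV} sends $F^pH^k(M,\lambda)$ onto the $p$-th step
of the Hodge filtration, for all $p$ and $k$. In particular, the Hodge
filtration, viewed on Aomoto cohomology, depends only on $M$ and
$\lambda$.
\end{thm}

\begin{proof}
Write $\Omega^\bullet=\Omega^\bullet_Y(\log E)$, with differential
$\nabla$. No residue $\lambda_Z$ is a positive integer, so
$\Omega^\bullet$ computes $H^*(U,\cV_\lambda)$ by \cite{De1}, II.6. By
Theorem \ref{thmForms} its hypercohomology is the cohomology of its
complex of global sections, which is $(B,\omega_\lambda)$. This is the
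isomorphism in the statement.

Put $E_-=\sum_{Z\in\cG_-}E_Z$. The residue of $\nabla$ on $\cO_Y(-E_-)$
along $E_Z$ is $\lambda_Z+1$ if $Z\in\cG_-$, and is $\lambda_Z$ otherwise.
By hypothesis these numbers lie in $[0,1)$, so
$\overline\cV_\lambda=\cO_Y(-E_-)$. The $p$-th step of the Hodge
filtration is thus the image of
\begin{equation}\label{geomF}
{\mathbb H}^k(Y,\Omega^{\ge p}(-E_-))\ra{\mathbb H}^k(Y,\Omega^\bullet).
\end{equation}

The ideal of $Y_\sigma$ generates a subcomplex of $\Omega^\bullet$, so
$\Omega^\bullet\otimes\cO_{Y_\sigma}$ is a complex. Since $E_-$ has simple
normal crossings and each $\Omega^p$ is locally free, there is an exact
sequence of complexes
\begin{equation}\label{resolution}
0\ra\Omega^\bullet(-E_-)\ra\Omega^\bullet\ra
\bigoplus_{|\sigma|=1}\Omega^\bullet\otimes\cO_{Y_\sigma}\ra
\bigoplus_{|\sigma|=2}\Omega^\bullet\otimes\cO_{Y_\sigma}\ra\cdots,
\end{equation}
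where $\sigma$ runs over the nested subsets of $\cG_-$. The residue
sequence
$$0\ra\Omega^1_{Y_\sigma}(\log E^\sigma)\ra\Omega^1\otimes\cO_{Y_\sigma}
\ra\cO_{Y_\sigma}^{\oplus\sigma}\ra0$$
is split by the forms $\omega_{m^Z}$ with $Z\in\sigma$. Hence, as sheaves
of graded algebras,
$$\Omega^\bullet\otimes\cO_{Y_\sigma}=
\Omega^\bullet_{Y_\sigma}(\log E^\sigma)\otimes
\bigwedge(\omega_{m^Z}\,|\,Z\in\sigma).$$
By Theorem \ref{thmForms} and Lemma \ref{lemLocal}, these sheaves have no
higher cohomology, and their global sections form the quotient
$B(\sigma)$ of $B$. The elements of $B$ are closed forms, so $\nabla$
acts on $B(\sigma)$ as multiplication by $\omega_\lambda$.

It follows from (\ref{resolution}) that the hypercohomology of
$\Omega^{\ge p}(-E_-)$ is the cohomology of $G^pT$, and that
(\ref{geomF}) is the map induced by $\pi$. Proposition \ref{propModel}
completes the proof.
\end{proof}

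\noindent{\bf Milnor fibers.} Let $f=\prod_ef_e^{a_e}$ have degree $d$,
where the $a_e$ are positive integers. Let $M_f=f^{-1}(1)$ be its Milnor
fiber, and let $n_\alpha(f)$ be the multiplicity of $\alpha$ in its
spectrum. We use the conventions of \cite{Bu}. Fix $0<c<d$, and suppose
that
\begin{equation}\label{lift}
\lambda_e\equiv-ca_e/d\pmod{\bZ}\qquad\text{for all }e\in S.
\end{equation}
By \cite{Bu}, Section 4, the $e^{-2\pi ic/d}$-eigenspace of the monodromy
on $H^k(M_f,\bC)$ is $H^k(U,\cV_\lambda)$ as a filtered space, and
$$n_{c/d+q}(f)=\sum_k(-1)^{k-n}\dim\Gr_F^{n-q}H^k(U,\cV_\lambda)
\qquad(0\le q\le n).$$

\begin{cor}\label{corMilnor}
Suppose that $\lambda$ satisfies (\ref{lift}) and that $-1\le\lambda_Z<1$
for all $Z\in\cG$. Then in every degree $k$, the
$e^{-2\pi ic/d}$-eigenspace of $H^k(M_f,\bC)$ with its Hodge filtration is
$(H^k(M,\lambda),F)$. If in addition $\lambda$ is non-resonant, then
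$$n_{c/d+q}(f)=\dim H^{n-q,q},$$
and the twisted intersection form has signature
$\sum_q(-1)^qn_{c/d+q}(f)$.
\end{cor}

\begin{proof}
Combine Theorem \ref{thmComparison} with Corollary \ref{corGeneric}.
\end{proof}

\section{Examples}

\noindent(a) Let $M$ have rank two, with $a$ positive weights, $b$
negative weights, and no zero weight. Then
$H^1(M,\lambda)=R/\bC\lambda$ and $Q(m,m)=\sum|m_e|^2/\lambda_e$. The
summand $H^{1,0}$ consists of the vectors of $R$ supported on the
positive elements, and $H^{0,1}$ of those supported on the negative
ones. Their dimensions are $a-1$ and $b-1$.

For $f=xy(x+y)$ and $c=2$ take $\lambda=(1/3,1/3,-2/3)$, and for $c=1$
take its negative. Corollary \ref{corMilnor} gives
$n_{2/3}=n_{4/3}=1$ and $n_{1/3}=n_{5/3}=0$, as in \cite{Bu}.

\medskip
\noindent(b) Let $M$ be the matroid of the complete graph on four
vertices, so that $f$ is the reduced braid arrangement of degree $6$.
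For $c=4$, give the edges $14$ and $23$ the weight $-2/3$, and the other
edges the weight $1/3$. The four triangles have weight zero, so
$\lambda$ is resonant. The space $H^1(M,\lambda)$ is known to have
dimension one. It is spanned by the class of
$$\tau_{12}+\tau_{34}-\tau_{13}-\tau_{24},$$
which is a cocycle of type $(1,0)$. So the corresponding eigenspace of
$H^1(M_f,\bC)$ lies in $F^1$, and it contributes $-1$ to $n_{5/3}(f)$.

\medskip
\noindent(c) Let $M$ be the Fano matroid, which has no complex
realization. Here $\cG$ consists of the seven points and the seven
lines. The polynomial $b_\sigma(t)$ is $1+6t+8t^2$, $1+2t$, or $1$,
according as $|\sigma|$ is $0$, $1$, or $2$. Give one point the weight
$7$, a second point the weight $3$, and the other five the weight $-2$.
Then $\lambda$ is non-resonant, and $\cG_-$ consists of five points and
four lines, with ten incidences. The right side of Corollary
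\ref{corFormula} is
$$1+6t+8t^2-9(1+t)(1+2t)+10(1+t)^2=2-t.$$
Hence $H^{0,2}$, $H^{1,1}$, $H^{2,0}$ have dimensions $2$, $1$, $0$. The
twisted intersection form has two positive squares and one negative
square.

\medskip
\noindent(d) For a reduced arrangement of $d$ lines with $\nu_m$ points
of multiplicity $m$, the formula of \cite{BS} reads
$$n_{c/d}=\binom{c-1}{2}-\sum_{m\ge3}\nu_m
\binom{\lceil cm/d\rceil-1}{2}.$$
For the Fano matroid and $c=5$ it gives $6-7=-1$. This character is
nontrivial on every flat of $\cG$. For a complex arrangement that would
force the cohomology into degree two, and the number would be a
dimension. So the Hodge numbers given by the spectrum formula cannot be
realized for all matroids and all characters.

This is consistent with our results. A lift (\ref{lift}) with entries in
$[-1,1)$ has exactly two entries equal to $-5/7$, and five equal to
$2/7$. The line through those two points has weight $-8/7$, which is
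outside the range of Theorem \ref{thmComparison}.

\end{document}
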